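\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\wh}{\widehat}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{On the large spectrum and Bogolyubov's lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if $A$ has density $\alpha$ in a finite Abelian group, then every subset of its $\epsilon$-spectrum has a subset of relative size $\Omega_\eta(\epsilon^{2+\eta})$ and dimension $O_\eta(\log(2/\alpha)\log^{O(1)}(2/\epsilon))$. The exponent $2$ is best possible. We also show that for $A\subset\F_2^n$ the sumset $A+A$ need not contain even one percent of any affine subspace of codimension $O(\log\alpha^{-1})$.
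\end{abstract}

\maketitle

\section{Introduction}

Our main result describes the large Fourier coefficients of a dense set. Write $\Spec_\epsilon(1_A)$ for the set of characters $\gamma$ with $|\wh{1_A}(\gamma)|\geq\epsilon\wh{1_A}(0)$. Say that a set of characters has \emph{dimension} at most $d$ if it lies in the $\{-1,0,1\}$-span of at most $d$ characters.

\begin{theorem}\label{thm.spec}
There is an absolute constant $C$ for which the following holds. Suppose that $\epsilon,\eta\in(0,1]$, that $A$ has density $\alpha>0$ in a finite Abelian group, and that $\Delta\subset\Spec_\epsilon(1_A)$. Then there is a set $\Delta'\subset\Delta$ with
\begin{equation*}
|\Delta'|=\Omega_\eta(\epsilon^{2+\eta}|\Delta|)\quad\textrm{and}\quad\dim\Delta'=O_\eta\big(\log(2/\alpha)\log^C(2/\epsilon)\big).
\end{equation*}
\end{theorem}

Results of this kind control the rank of the Bohr sets in proofs of Roth's theorem. Chang \cite{cha} showed that all of $\Delta$ has dimension $O(\epsilon^{-2}\log(2/\alpha))$, and this is the estimate used by Sanders in \cite{san1}. Building on work of Bateman and Katz \cite{batkat}, Bloom \cite{blo} showed that a proportion $\Omega(\epsilon)$ of $\Delta$ has dimension $O(\epsilon^{-1}\log(2/\alpha))$; see Lee \cite{lee} for another proof. Bloom's theorem is the closest earlier result that we know. In both theorems the dimension is polynomial in $\epsilon^{-1}$, whereas in Theorem \ref{thm.spec} it is polylogarithmic. Applying Theorem \ref{thm.spec} about $\epsilon^{-1-\eta}$ times, removing $\Delta'$ each time, recovers Bloom's theorem up to a factor $\epsilon^{-o(1)}$.

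The exponent $2$ cannot be lowered. For $1\leq L\leq n/4$ the Hamming ball
\begin{equation}\label{eqn.ball}
A=\{x\in\F_2^n:n-2|x|\geq\sqrt{Ln}\}
\end{equation}
has density $\exp(-O(L))$, and by symmetry the $n$ coordinate characters lie in $\Spec_\epsilon(1_A)$ with $\epsilon=\sqrt{L/n}$. A set of dimension $d$ contains at most a proportion $d\epsilon^2/L$ of them. Taking $A$ to be a subspace shows that the factor $\log(2/\alpha)$ is needed too.

The other main tool of \cite{san1} is the almost-periodicity lemma of Croot and Sisask \cite{crosis}. Sanders \cite{san2} used it to show that if $A\subset\F_2^n$ has density $\alpha$, then $A+A$ contains $99\%$ of an affine subspace of codimension $O(\log^4(2/\alpha))$. The power $4$ was recently reduced to $3$ by Fei \cite{fei} and by Hosseini, Kelley and Lovett \cite{hkl}. The strong form of the polynomial Bogolyubov conjecture (see the survey \cite{wol}) asks for the power $1$. Our second result is that this form is false.

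\begin{theorem}\label{thm.bog}
There is an absolute constant $c>0$, and there are sets $A\subset\F_2^n$ of arbitrarily small density $\alpha>0$, such that
\begin{equation*}
|(A+A)\cap V|\leq\exp\big(-c\sqrt{\log\alpha^{-1}}\big)|V|
\end{equation*}
for every affine subspace $V$ of codimension at most $c\log\alpha^{-1}\sqrt{\log\log\alpha^{-1}}$.
\end{theorem}

A barrier to almost-periodicity in total variation is proved in \cite[Theorem 4]{hkl}. Theorem \ref{thm.bog} concerns the sumset itself and so does not depend on the method of proof. It leaves open the form of the conjecture with three or more summands.

We should say plainly where we fall short. The question behind this work is how large a subset of $\{1,\dots,N\}$ without three-term progressions can be. After the breakthrough of Kelley and Meka \cite{kelmek} and its refinement by Bloom and Sisask \cite{blosis}, Raghavan \cite{rag} proved the upper bound $N\exp(-\log^{1/6-o(1)}N)$, while Behrend's construction \cite{beh} has size $N\exp(-O(\log^{1/2}N))$. We prove no new bound for this problem. What Theorem \ref{thm.spec} does give for sets with few progressions, and what is missing, is recorded at the end of \S\ref{sec.main}.

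\section{Notation}

Throughout, $G$ is a finite Abelian group with Haar probability measure $\mu_G$, and $\|\cdot\|_p$ is the norm of $L^p(\mu_G)$. The dual group $\wh G$ is written additively. We put $\wh f(\gamma):=\int f\overline\gamma\,d\mu_G$ and
\begin{equation*}
\Spec_\epsilon(f):=\{\gamma\in\wh G:|\wh f(\gamma)|\geq\epsilon\|f\|_1\}.
\end{equation*}

For a function $a$ on $\wh G$ we write $\check a:=\sum_\gamma a(\gamma)\gamma$. We write $a^{*k}$ for its $k$-fold convolution with respect to counting measure, with $a^{*0}$ the unit mass at $0$. By Parseval's theorem
\begin{equation}\label{eqn.par}
\|\check a\|_{2k}^{2k}=\sum_{\sigma\in\wh G}|a^{*k}(\sigma)|^2
\end{equation}
for all integers $k\geq1$. It follows that
\begin{equation}\label{eqn.maj}
\|\check a\|_{2k}\leq\|\check b\|_{2k}\quad\textrm{whenever }|a|\leq b\textrm{ point-wise.}
\end{equation}

Probability measures on $\wh G$ are identified with their mass functions. If $\omega$ is one and $\omega(\Delta)>0$, then $\omega_\Delta:=\omega1_\Delta/\omega(\Delta)$. We measure the additive energy of $\omega$ by
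\begin{equation*}
t_k(\omega):=-\log\|\check\omega\|_{2k}.
\end{equation*}
By (\ref{eqn.par}), two independent $k$-step random walks with step distribution $\omega$ end at the same point with probability $\exp(-2kt_k(\omega))$. Since $|\check\omega|\leq1=\check\omega(0)$, the numbers $t_k(\omega)$ are finite, non-negative and non-increasing in $k$.

The only fact we need about relative entropy is that $\sum p\log(p/q)\geq0$ for probability measures $p$ and $q$. Logarithms are natural unless a base is shown, and implied constants are absolute except for the dependence shown by subscripts.

\section{Energy and the large spectrum}

Both results in this section are standard. The first says that any measure on a large spectrum has large energy. It goes back to Shkredov \cite{shk} and is also the starting point of \cite{batkat,blo}.

\begin{lemma}\label{lem.energy}
Suppose that $f\not\equiv0$ and that $\omega$ is a probability measure supported on $\Spec_\epsilon(f)$. Then for all integers $k\geq1$
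\begin{equation*}
t_k(\omega)\leq\log\epsilon^{-1}+k^{-1}\log(\|f\|_2/\|f\|_1).
\end{equation*}
\end{lemma}

\begin{proof}
Let $a:=\omega\wh f/|\wh f|$ on the support of $\omega$, and $a:=0$ elsewhere. By Parseval's theorem, H\"older's inequality and (\ref{eqn.maj}),
\begin{equation*}
\epsilon\|f\|_1\leq\sum_\gamma\wh f(\gamma)\overline{a(\gamma)}\leq\|f\|_{2k/(2k-1)}\|\check a\|_{2k}\leq\|f\|_1^{1-1/k}\|f\|_2^{1/k}\|\check\omega\|_{2k}.\qedhere
\end{equation*}
\end{proof}

The second deals with measures of very large energy. It relies on Chang's theorem \cite{cha} (see also \cite[Lemma 4.36]{taovu}), which states that if $X\subset G$ has density $\tau>0$ then $\Spec_\epsilon(1_X)$ has dimension $O(\epsilon^{-2}\log(2/\tau))$.

\begin{lemma}\label{lem.end}
Suppose that $\omega$ is a probability measure on $\wh G$ with $\|\check\omega\|_{2k}\geq\epsilon>0$. Then there is a set $\Delta$ with $\omega(\Delta)\geq\epsilon/8$ and $\dim\Delta=O(k\epsilon^{-2}\log(2/\epsilon))$.
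\end{lemma}

\begin{proof}
Since $|\check\omega|\leq1$, the set on which $|\check\omega|\geq\epsilon/2$ has density at least $\epsilon^{2k}-(\epsilon/2)^{2k}\geq3\epsilon^{2k}/4$. Splitting the plane into three equal sectors, we find a set $X$ of density at least $\epsilon^{2k}/4$, and a $z$ with $|z|=1$, such that $\operatorname{Re}(z\check\omega)\geq\epsilon/4$ on $X$. Integrating over $X$ gives
\begin{equation*}
\sum_\gamma\omega(\gamma)|\wh{1_X}(\gamma)|\geq\epsilon\mu_G(X)/4.
\end{equation*}
As $|\wh{1_X}|\leq\mu_G(X)$, the set $\Delta:=\Spec_{\epsilon/8}(1_X)$ has $\omega(\Delta)\geq\epsilon/8$. Chang's theorem bounds its dimension.
\end{proof}

\section{Conditioning on a sum}

We want to pass from a measure of moderate energy to a part of it which has energy large enough for Lemma \ref{lem.end}. An example shows what is required.

Take $A$ as in (\ref{eqn.ball}) with $2\leq L\ll\sqrt n$, and let $\Delta$ consist of the characters $e_i+e_j$, regarded as the edges of a complete graph on $n$ vertices. These lie in the $\epsilon$-spectrum with $\epsilon$ about $L/n$. A clique on $L$ vertices has dimension less than $L$ and contains a proportion about $\epsilon^2$ of the edges, so it is the kind of set we are looking for. The random sampling used in \cite{batkat,blo} does not find it, because the span of $L$ random edges typically contains no other edge.

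Suppose instead that we are told only the \emph{sum} of $L$ random edges. The sum is typically a set of $2L$ vertices, and given the sum, the first edge is essentially uniform on the clique that these vertices span. So conditioning on the sum finds the clique.

In general, conditioning on the sum $\sigma$ of $n$ independent samples from $\omega$ gives each sample a new law $\nu$. If the samples are still nearly independent, then $n$ independent samples from $\nu$ have a good chance of summing to $\sigma$, and so $\nu$ has very large energy. A telescoping argument will find an $n$ for which this happens.

Conditioning on a sum is the transform of Katz and Koester \cite{katkoe}, here applied in the dual group and with many summands. Its entropic form is central to the work of Gowers, Green, Manners and Tao \cite{ggmt}. The comparison of a conditioned sample with the product of its marginals follows Csisz\'ar \cite{csi}, and the telescoping is in the spirit of correlation rounding \cite{ragtan}.

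\begin{lemma}\label{lem.cond}
Suppose that $\omega$ is a probability measure on $\wh G$, that $\theta\in(0,1]$, and that $1\leq l<M$ are integers. Put
\begin{equation*}
b:=2t_{2M}(\omega)+\frac{4M}{l}\big(t_M(\omega)-t_{2M}(\omega)\big).
\end{equation*}
Then there is a positive integer $n\leq M$ and a function $v:\wh G\to[0,\infty)$ with $\sum_\gamma\omega(\gamma)v(\gamma)=1$, such that $w:=\omega v\max\{v,1\}^{-\theta}$ satisfies
\begin{equation*}
\|\check w\|_{2n}\geq\exp\left(-\frac{b}{\log(M/l)}-\theta(b+1)\right).
\end{equation*}
\end{lemma}

\begin{proof}
Write $t_k:=t_k(\omega)$ and $r_n:=\omega^{*n}$. Take independent samples $\gamma_1,\dots,\gamma_M,\gamma_1',\dots,\gamma_M'$ from $\omega$ and condition on the event
\begin{equation}\label{eqn.event}
\gamma_1+\dots+\gamma_M=\gamma_1'+\dots+\gamma_M',
\end{equation}
which has probability $\exp(-2Mt_M)$. All expectations below refer to the conditioned law. For $0\leq n\leq M$ put
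\begin{equation*}
\sigma_n:=\gamma_1+\dots+\gamma_n\quad\textrm{and}\quad a_n:=-\E\log r_n(\sigma_n)\geq0.
\end{equation*}

We begin by bounding $a_l$. The law of $\sigma_l$ is
\begin{equation*}
p(\sigma)=\exp(2Mt_M)r_l(\sigma)q(\sigma),
\end{equation*}
where $q$ is the law of $\gamma_1'+\dots+\gamma_M'-\gamma_{l+1}-\dots-\gamma_M$ before conditioning. Since $|\check q|=|\check\omega|^{2M-l}$, Parseval's theorem gives
\begin{equation*}
\sum_\sigma q(\sigma)^2=\exp(-2(2M-l)t_{2M-l})\leq\exp(-2(2M-l)t_{2M}).
\end{equation*}
Now
\begin{equation*}
a_l=\E\log\frac{p(\sigma_l)}{r_l(\sigma_l)^2}-\E\log\frac{p(\sigma_l)}{r_l(\sigma_l)},
\end{equation*}
and the second expectation is a relative entropy, so it is non-negative. Applying Jensen's inequality to the first we get
\begin{equation}\label{eqn.al}
a_l\leq\log\sum_{\sigma\in\supp p}\frac{p(\sigma)^2}{r_l(\sigma)^2}\leq4Mt_M-2(2M-l)t_{2M}=lb.
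\end{equation}

Next we measure how far the samples are from being independent given their sum. Fix $1\leq n\leq M$. The event (\ref{eqn.event}) depends on $\gamma_1,\dots,\gamma_n$ only through $\sigma_n$. Hence, given $\sigma_n=\sigma$, the tuple $(\gamma_1,\dots,\gamma_n)$ has law
\begin{equation*}
Q_\sigma(x_1,\dots,x_n)=\frac{\omega(x_1)\cdots\omega(x_n)}{r_n(\sigma)}1_{\{x_1+\dots+x_n=\sigma\}}.
\end{equation*}
Each coordinate of this tuple has law $\omega v_\sigma$, where $v_\sigma(\gamma):=r_{n-1}(\sigma-\gamma)/r_n(\sigma)$. In particular $v_{\sigma_n}(\gamma_n)=r_{n-1}(\sigma_{n-1})/r_n(\sigma_n)$, so by symmetry
\begin{equation*}
\kappa_n:=a_n-a_{n-1}=\E\log v_{\sigma_n}(\gamma_i)\quad\textrm{for all }1\leq i\leq n.
\end{equation*}
It follows that
\begin{equation}\label{eqn.dn}
d_n:=\frac1n\E\log\frac{Q_{\sigma_n}(\gamma_1,\dots,\gamma_n)}{\prod_{i=1}^n(\omega v_{\sigma_n})(\gamma_i)}=\frac{a_n}{n}-\kappa_n.
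\end{equation}
This is an average of relative entropies, so $d_n\geq0$. For $n\geq2$ we may rewrite (\ref{eqn.dn}) as
\begin{equation*}
\frac{d_n}{n-1}=\frac{a_{n-1}}{n-1}-\frac{a_n}{n}.
\end{equation*}
Thus $a_n/n$ is non-increasing, and by (\ref{eqn.al}) we have $\sum_{n=l+1}^Md_n/(n-1)\leq b$. Since $\sum_{n=l+1}^M1/(n-1)\geq\log(M/l)$, there is some $n\in(l,M]$ with
\begin{equation}\label{eqn.goodn}
d_n\leq\frac{b}{\log(M/l)}\quad\textrm{and}\quad\kappa_n\leq\frac{a_n}{n}\leq b.
\end{equation}

Fix this $n$ and put $w_\sigma:=\omega v_\sigma\max\{v_\sigma,1\}^{-\theta}$. Since $x\log x^{-1}\leq1$ on $(0,1]$, we have
\begin{equation*}
\E\log\max\{v_{\sigma_n}(\gamma_i),1\}\leq\kappa_n+1\quad\textrm{for all }1\leq i\leq n.
\end{equation*}
As $w_\sigma$ vanishes off the support of $\omega$, we also have
\begin{equation*}
w_\sigma^{*n}(\sigma)=\E\left(\left.\frac{\prod_{i=1}^nw_\sigma(\gamma_i)}{Q_\sigma(\gamma_1,\dots,\gamma_n)}\,\right|\,\sigma_n=\sigma\right).
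\end{equation*}
Jensen's inequality and (\ref{eqn.dn}) now give
\begin{equation*}
\frac1n\E\log w_{\sigma_n}^{*n}(\sigma_n)\geq-d_n-\theta(\kappa_n+1).
\end{equation*}
Choose a value $\sigma$ of $\sigma_n$ which does at least as well as this average, and put $v:=v_\sigma$ and $w:=w_\sigma$. Then
\begin{equation*}
w^{*n}(\sigma)=\int\check w^n\overline\sigma\,d\mu_G\leq\|\check w\|_{2n}^n,
\end{equation*}
and the lemma follows from (\ref{eqn.goodn}).
\end{proof}

The damping factor $\max\{v,1\}^{-\theta}$ stops the energy from being carried by very large values of $v$. This lets us replace $w$ by the restriction of $\omega$ to a level set of $v$, which is the form we shall iterate.

\begin{proposition}\label{prop.step}
For every $\theta\in(0,1]$ there is some $K=K(\theta)\geq2$ with the following property. Suppose that $\omega$ is a probability measure on $\wh G$ with $t_k(\omega)\leq t$. Then there is a set $\Delta$ and a positive integer $n\leq Kk$ such that
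\begin{equation*}
\omega(\Delta)\geq K^{-1}\exp(-(2+6\theta)t)\quad\textrm{and}\quad t_n(\omega_\Delta)\leq4\theta t+\log K.
\end{equation*}
\end{proposition}

\begin{proof}
Put $R:=\lceil\exp(3\theta^{-2})\rceil$ and $I:=\lceil4R\theta^{-2}\rceil$. The numbers $t_{2^iRk}(\omega)$, for $0\leq i\leq I$, are non-increasing and lie in $[0,t]$. Hence there is some $i<I$ for which $M:=2^iRk$ satisfies
\begin{equation*}
t_M(\omega)-t_{2M}(\omega)\leq t/I.
\end{equation*}
Apply Lemma \ref{lem.cond} with this $M$ and with $l:=2^ik$. We have $b\leq(2+\theta^2)t$ and $b/\log R\leq\theta^2t$. Writing $s:=(2+2\theta)t$, we therefore get $n\leq2^IRk$, $v$ and $w$ with
\begin{equation}\label{eqn.wlarge}
\|\check w\|_{2n}\geq\exp(-1-\theta s).
\end{equation}

Partition the support of $\omega$ into the sets
\begin{equation*}
\Delta_0:=\{\gamma:v(\gamma)\leq1\}\quad\textrm{and}\quad\Delta_j:=\{\gamma:e^{j-1}<v(\gamma)\leq e^j\}\textrm{ for }j\geq1,
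\end{equation*}
and ignore those which are empty. Put
\begin{equation*}
x_j:=e^{j-1}\omega(\Delta_j)\quad\textrm{and}\quad y_j:=\exp(-t_n(\omega_{\Delta_j})).
\end{equation*}
We have $y_j\leq1$, and $x_j\leq1$ because $\sum\omega v=1$. Moreover $w\leq e^{(1-\theta)j}\omega$ on $\Delta_j$. The triangle inequality, (\ref{eqn.maj}) and (\ref{eqn.wlarge}) then give
\begin{equation*}
\sum_{j\geq0}e^{-\theta j}x_jy_j\geq\exp(-2-\theta s).
\end{equation*}
Let $J:=\lceil s+\theta^{-1}\log(2e^2\theta^{-1})\rceil$. The terms with $j>J$ contribute at most $\theta^{-1}e^{-\theta J}$, which is at most half of the right hand side. Since $\sum_{j\geq0}e^{-\theta j}\leq2\theta^{-1}$, there is some $j\leq J$ with
\begin{equation*}
x_jy_j\geq\frac{\theta}{4e^2}\exp(-\theta s).
\end{equation*}
The same lower bound holds for each of $x_j$ and $y_j$ separately. Consequently
\begin{equation*}
t_n(\omega_{\Delta_j})\leq\theta s+O_\theta(1)\quad\textrm{and}\quad\omega(\Delta_j)\geq e^{-J}x_j=\Omega_\theta(\exp(-(1+\theta)s)).
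\end{equation*}
As $s\leq4t$ and $(1+\theta)s\leq(2+6\theta)t$, we may take $\Delta:=\Delta_j$.
\end{proof}

\section{Proof of the main theorem}\label{sec.main}

We shall deduce Theorem \ref{thm.spec} from an inverse theorem for random walks, in which no set $A$ appears.

\begin{theorem}\label{thm.walk}
There is an absolute constant $C$ for which the following holds. Suppose that $\eta\in(0,1]$ and that $\omega$ is a probability measure on $\wh G$ with $t_k(\omega)\leq t$. Then there is a set $\Delta\subset\wh G$ with
\begin{equation*}
\omega(\Delta)=\Omega_\eta(\exp(-(2+\eta)t))\quad\textrm{and}\quad\dim\Delta=O_\eta(k(1+t)^C).
\end{equation*}
\end{theorem}

\begin{proof}
Put $\theta:=\eta/30$ and $u_0:=4\theta t+\log K(\theta)$. Proposition \ref{prop.step} supplies a set $\Delta^{(0)}$ and an integer $k_0\leq K(\theta)k$ with
\begin{equation*}
\omega(\Delta^{(0)})\geq K(\theta)^{-1}\exp(-(2+6\theta)t)\quad\textrm{and}\quad t_{k_0}(\omega_{\Delta^{(0)}})\leq u_0.
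\end{equation*}

From now on we use the proposition with parameter $1/16$. Write $K_0:=K(1/16)$, $u_*:=4\log K_0>1$ and $u_i:=2^{-i}u_0$. Suppose that at stage $i$ we have
\begin{equation*}
t_{k_i}(\omega_{\Delta^{(i)}})\leq u_i\quad\textrm{and}\quad u_i\geq u_*.
\end{equation*}
Applying the proposition to $\omega_{\Delta^{(i)}}$ we obtain $\Delta^{(i+1)}\subset\Delta^{(i)}$ and $k_{i+1}\leq K_0k_i$ with
\begin{equation*}
\frac{\omega(\Delta^{(i+1)})}{\omega(\Delta^{(i)})}\geq K_0^{-1}\exp(-19u_i/8)\geq\exp(-3u_i)
\end{equation*}
and
\begin{equation*}
t_{k_{i+1}}(\omega_{\Delta^{(i+1)}})\leq u_i/4+\log K_0\leq u_{i+1}.
\end{equation*}

We stop at the first $i$ with $u_i<u_*$, so that $i\leq1+\log_2(1+u_0)$. With $C:=\log_2K_0$ we then have
\begin{equation*}
k_i=O_\eta(k(1+t)^C)\quad\textrm{and}\quad\omega(\Delta^{(i)})\geq e^{-6u_0}\omega(\Delta^{(0)})=\Omega_\eta(\exp(-(2+30\theta)t)).
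\end{equation*}
Finally, apply Lemma \ref{lem.end} to $\omega_{\Delta^{(i)}}$, with the absolute constant $e^{-u_*}$ in place of $\epsilon$. It gives a set of dimension $O(k_i)$ which carries a proportion $\Omega(1)$ of $\omega(\Delta^{(i)})$.
\end{proof}

Combining this with Lemma \ref{lem.energy} gives a weighted form of Theorem \ref{thm.spec}. The theorem itself is the case in which $f=1_A$ and $\omega$ is uniform on the given subset of the spectrum.

\begin{corollary}\label{cor.weight}
Suppose that $\epsilon,\eta\in(0,1]$, that $f\not\equiv0$, and that $\omega$ is a probability measure supported on $\Spec_\epsilon(f)$. Then there is a set $\Delta\subset\supp\omega$ with
\begin{equation*}
\omega(\Delta)=\Omega_\eta(\epsilon^{2+\eta})\quad\textrm{and}\quad\dim\Delta=O_\eta\big(\log(2\|f\|_2/\|f\|_1)\log^C(2/\epsilon)\big).
\end{equation*}
\end{corollary}

\begin{proof}
Take $k:=\lceil\log(2\|f\|_2/\|f\|_1)\rceil$. By Lemma \ref{lem.energy} we have $t_k(\omega)\leq1+\log\epsilon^{-1}$. Apply Theorem \ref{thm.walk} and intersect the resulting set with $\supp\omega$.
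\end{proof}

\subsection{Consequences for increment arguments}
In the energy increment method of \cite{san1}, the energy on an $\epsilon$-spectrum is collected on a Bohr set whose rank grows like $\epsilon^{-2}$. We can now collect a near-optimal share of it with rank only polylogarithmic in $\epsilon^{-1}$.

\begin{corollary}\label{cor.inc}
Suppose that $\epsilon,\eta\in(0,1]$, that $X\subset G$ has density $\tau>0$, and that $g\in L^2(\mu_G)$. Then there is a set $\Lambda$ of at most $d=O_\eta(\log(2/\tau)\log^C(2/\epsilon))$ characters such that the uniform probability measure $\beta$ on the Bohr set
\begin{equation*}
B:=\{x\in G:|1-\lambda(x)|\leq1/(2d)\textrm{ for all }\lambda\in\Lambda\}
\end{equation*}
satisfies
\begin{equation*}
\|g\ast\beta\|_2^2=\Omega_\eta\Big(\epsilon^{2+\eta}\sum_{\gamma\in\Spec_\epsilon(1_X)}|\wh g(\gamma)|^2\Big).
\end{equation*}
\end{corollary}

\begin{proof}
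We may assume that the sum is non-zero. Apply Corollary \ref{cor.weight} with $\omega$ proportional to $|\wh g|^2$ on $\Spec_\epsilon(1_X)$, and let $\Lambda$ witness the dimension of $\Delta$. If $\gamma\in\Delta$ then $|1-\gamma|\leq1/2$ on $B$, whence $|\wh\beta(\gamma)|\geq1/2$. The result follows from Parseval's theorem.
\end{proof}

For sets with few three-term progressions we get the following.

\begin{corollary}\label{cor.roth}
Suppose that $\eta\in(0,1]$, that $G$ has odd order, and that $A\subset G$ has density $\alpha>0$. Suppose further that there are at most $\alpha^3|G|^2/2$ pairs $(x,y)$ with $x,x+y,x+2y\in A$. Then there is some $\epsilon\in(0,1]$ and a set $\Delta\subset\Spec_\epsilon(1_A)\setminus\{0\}$ with
\begin{equation*}
\sum_{\gamma\in\Delta}|\wh{1_A}(\gamma)|=\Omega_\eta(\epsilon^\eta\alpha)\quad\textrm{and}\quad\dim\Delta=O_\eta\big(\log(2/\alpha)\log^C(2/\epsilon)\big).
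\end{equation*}
\end{corollary}

\begin{proof}
Put $h:=\alpha^{-1}\wh{1_A}$. The hypothesis says that $\sum_\gamma h(\gamma)^2h(-2\gamma)\leq1/2$, and the term $\gamma=0$ equals $1$. Since $\gamma\mapsto-2\gamma$ permutes the non-zero characters, H\"older's inequality gives $\sum_{\gamma\neq0}|h(\gamma)|^3\geq1/2$. Hence there is some $\epsilon=2^{-j}$ for which the set $\Gamma:=\{\gamma\neq0:\epsilon<|h(\gamma)|\leq2\epsilon\}$ has
\begin{equation*}
\sum_{\gamma\in\Gamma}|h(\gamma)|^3=\Omega_\eta(\epsilon^{\eta/2}).
\end{equation*}
Apply Corollary \ref{cor.weight} with parameter $\eta/2$ and with $\omega$ proportional to $|h|^31_\Gamma$. We obtain $\Delta\subset\Gamma$ of the stated dimension with $\sum_{\gamma\in\Delta}|h(\gamma)|^3=\Omega_\eta(\epsilon^{2+\eta})$. It remains to use $|h|^2\leq4\epsilon^2$ on $\Gamma$.
\end{proof}

One would like to turn this Fourier mass into a density increment of comparable size on a Bohr set of rank close to $\log(2/\alpha)$. We have not been able to do so, for two reasons. The phases of the coefficients on $\Delta$ may cancel, and $\epsilon$ may be as small as a power of $\alpha$. For small $\epsilon$ it would be useful to know whether the factor $\log^C(2/\epsilon)$ in Theorem \ref{thm.spec} can be removed.

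\section{Sumsets and subspaces}

We turn to Theorem \ref{thm.bog}. Ruzsa's niveau sets \cite{ruz}, in the finite field form described by Green \cite{gre}, have constant density, and their sumsets contain no affine subspace of small codimension. These sumsets miss very few points, so they do contain $99\%$ of a large subspace. The idea is that taking a high Cartesian power turns a single missing point into a missing $99\%$. Powers of Hamming balls are also used in \cite{hkl}, there to test the distribution of a sum against a Hamming weight.

We write $kB$ for the $k$-fold sumset of $B$.

\begin{lemma}\label{lem.tensor}
Suppose that $B\subset\F_2^m$, that $r\geq1$, and that $kB$ contains no affine subspace of codimension at most $r$. Put $A:=B^s\subset(\F_2^m)^s$. Then every affine subspace $V$ of codimension at most $rs/2$ has
\begin{equation*}
|kA\cap V|\leq\exp(-2^{-m-1}s)|V|.
\end{equation*}
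\end{lemma}

\begin{proof}
Write $V$ as a coset of a linear subspace $W$. For $1\leq i\leq s$ let $U_i\leq\F_2^m$ be the projection to the $i$th block of
\begin{equation*}
\{w\in W:w_1=\dots=w_{i-1}=0\}.
\end{equation*}
Then $\sum_i\dim U_i=\dim W$, so the codimensions of the $U_i$ sum to at most $rs/2$. In particular, at least $s/2$ of the $U_i$ have codimension at most $r$.

Choose $x\in V$ uniformly at random. Given $x_1,\dots,x_{i-1}$, the block $x_i$ is uniform on a coset of $U_i$. If $U_i$ has codimension at most $r$ then this coset is not contained in $kB$, so the conditional probability that $x_i\in kB$ is at most $1-2^{-m}$. Since $kA=(kB)^s$, the probability that $x\in kA$ is at most $(1-2^{-m})^{s/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.bog}]
Let $r$ be a large integer, put $m:=r^2$, and let
\begin{equation*}
B:=\{x\in\F_2^m:|x|<(m-r)/2\}.
\end{equation*}
By the central limit theorem the density of $B$ tends to $0.158\ldots$ as $r\to\infty$, so we may assume that it lies in $[1/8,1/4]$.

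Every element of $B+B$ has weight less than $m-r$. On the other hand, an affine subspace of codimension at most $r$ projects onto some set of $m-r$ coordinates, and so has an element of weight at least $m-r$. Thus $B$ satisfies the hypothesis of Lemma \ref{lem.tensor} with $k=2$.

Put $s:=4^m$ and $A:=B^s$. The density $\alpha$ of $A$ satisfies $s\log4\leq\log\alpha^{-1}\leq s\log8$, and $r=\sqrt{\log_4s}$. Hence
\begin{equation*}
rs/2=\Omega\big(\log\alpha^{-1}\sqrt{\log\log\alpha^{-1}}\big)\quad\textrm{and}\quad2^{-m-1}s=\sqrt s/2=\Omega\big(\sqrt{\log\alpha^{-1}}\big),
\end{equation*}
and the result follows from Lemma \ref{lem.tensor}.
\end{proof}

For more summands, the same lemma shows that the polynomial Bogolyubov conjecture follows from a statement which looks much weaker.

\begin{corollary}
Fix $k\geq1$ and $D>0$. Suppose that for all $n$ and all $A\subset\F_2^n$ of density $\alpha>0$, the set $kA$ has relative density at least $\alpha^{o(1)}$ on some affine subspace of codimension at most $D\log\alpha^{-1}$, where $o(1)\to0$ as $\alpha\to0$. Then for every $B\subset\F_2^m$ of density $\beta\in(0,1)$, the set $kB$ contains an affine subspace of codimension at most $\lceil2D\log\beta^{-1}\rceil$.
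\end{corollary}

\begin{proof}
Suppose that the conclusion fails for $B$, and apply Lemma \ref{lem.tensor} with $r:=\lceil2D\log\beta^{-1}\rceil$. The set $A=B^s$ has density $\alpha=\beta^s$. On every affine subspace of codimension at most $D\log\alpha^{-1}$, the relative density of $kA$ is at most $\alpha^\delta$, where $\delta:=2^{-m-1}/\log\beta^{-1}$ does not depend on $s$. Letting $s\to\infty$ contradicts the hypothesis.
\end{proof}

\end{document}
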